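\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{CorollaryA1}{Corollary A.1}
\newtheorem*{CorollaryB1}{Corollary B.1}
\newtheorem*{CorollaryB2}{Corollary B.2}
\numberwithin{equation}{section}

\def\a{\alpha}
\def\e{\varepsilon}
\def\P{\mathcal P}
\def\Q{\mathcal Q}
\def\M{\mathcal M}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Local pressure and symbolic extensions]{Local pressure and symbolic extensions for $C^{1+\alpha}$ maps in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

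\begin{document}

\begin{abstract}
A pressure measured inside small Bowen balls is defined and estimated for a $C^{1+\a}$ map of a closed manifold. Its potential records how far the singular values of the derivative are from being multiplicative along an orbit. The estimate shows that the metric entropy becomes upper semi-continuous when a fixed linear combination of the positive Lyapunov exponents is added to it, and that this sum is the entropy function of a symbolic extension. In particular every $C^r$ map, $r>1$, of a closed manifold of any dimension has a symbolic extension. This proves the existence statement in a conjecture of Downarowicz and Newhouse, which was known for maps in dimension at most two and for diffeomorphisms in dimension three.
\end{abstract}

\maketitle

\section{Introduction}

Entropy measures how much information an orbit produces, and it is natural to ask whether a system of finite entropy can be recorded with a finite alphabet. In topological dynamics this means finding a \emph{symbolic extension}, that is, a subshift which has the system as a factor. Finite entropy is not enough. Boyle and Downarowicz \cite{BD} showed that the answer depends on how entropy appears at smaller and smaller scales, as a function of the invariant measure.

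For smooth maps the answer depends on the regularity. Every $C^\infty$ map has a symbolic extension, by the work of Buzzi \cite{Buz} and of Boyle, Fiebig and Fiebig \cite{BFF}, which rests on Yomdin's theory \cite{Yom}. Downarowicz and Newhouse \cite{DN} found $C^1$ diffeomorphisms with no symbolic extension. They conjectured that an extension always exists in the intermediate classes $C^r$; the conjecture is now usually stated for all $r>1$. It was proved for one-dimensional maps by Downarowicz and Maass \cite{DM}, for surface maps by Burguet \cite{Bur1,Bur2}, and for diffeomorphisms in dimension three by Burguet and Liao \cite{BL}. To our knowledge it has remained open for maps in dimension at least three and for diffeomorphisms in dimension at least four.

The known proofs bound the entropy at small scales by the drop of a Lyapunov exponent, and their geometric part deals with curves. In arbitrary dimension, Liao, Tao, Tong and Yang \cite{LTTY} recently bounded the failure of upper semi-continuity of partial entropies, for $C^{1+\a}$ diffeomorphisms, by the drop of a sum of exponents. Their constant contains the inverse fourth power of a gap in the Lyapunov spectrum of the limit measure. For symbolic extensions one needs a constant that works for all measures at once.

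A related quantity is the unstable pressure of Hu, Wu and Zhu \cite{HWZ}, built on the unstable entropy of Hu, Hua and Wu \cite{HHW}. For a partially hyperbolic diffeomorphism they count orbits inside a local unstable leaf, with weights given by a potential. Expansion along the leaf leaves no room for complexity at small scales. Hence every fine partition sees all of the unstable entropy, the corresponding free energy is upper semi-continuous (see also \cite{Yang}), and equilibrium states always exist.

We adapt the idea of counting along leaves to maps with no invariant foliation. Lying on one $k$-dimensional unstable leaf is replaced by an inequality for pairs of orbits: the vector joining them is tangent, up to order $1+\a$ and a small additive error, to an expanded $k$-plane. This inequality deteriorates when the plane is expanded less than it could be. Our potential is chosen to pay for these events. We prove that the resulting local pressure is bounded by a constant depending only on the dimension and on $\a$ (Theorem C). This gives a uniform estimate of the entropy missed by a fine partition (Theorem B), and then the symbolic extension (Theorem A).

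The dependence on spectral gaps is removed by an induction on $k$. The $k$-dimensional inequality recovers at a rate proportional to the $k$-th expansion rate, so it may stay useless for a long time if that rate is small. During such a period we use the $(k-1)$-dimensional estimate, whose cost per unit time is proportional to the same $k$-th rate. The two effects cancel. Several ingredients come from earlier work. Correcting entropy by Lyapunov exponents is the idea of \cite{DM}, and sorting orbits by integer sequences of expansion defects is taken from \cite{Bur1,Bur2}. Decompositions of orbits into expanding and non-expanding stretches are classical in Pesin theory; see \cite{BCS} for their use in continuity problems.

The conjecture also has a quantitative form, which predicts that the extension can be chosen with entropy arbitrarily close to, or below, $h_{\rm top}(f)+dR(f)/(r-1)$. Here $d$ is the dimension and $R(f)$ is the growth rate of $\|Df^n\|$. We do not prove this sharp bound. For $1<r\le2$ we obtain it with $d$ replaced by $25d^3(d+1)$, and for $r>2$ our bound is the one for $r=2$.

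Section \ref{statements} contains the definitions and the results. The local pressure is estimated in Section \ref{pressure}. Section \ref{entropy} turns this into estimates for metric entropy, and Section \ref{extensions} produces the symbolic extension.

\section{Definitions and statements of results}\label{statements}

Throughout, $M$ is a smooth compact Riemannian manifold without boundary, of dimension $d\ge1$, and $f:M\to M$ is a $C^{1+\a}$ map with $0<\a\le1$. The map may be non-invertible and may have critical points. We write $\M_f(M)$ for the space of invariant Borel probability measures, and we fix the constant
\[
C:=50\,d^2/\a .
\]

Let $A$ be a linear map between $d$-dimensional Euclidean spaces, with singular values $a_1(A)\ge\dots\ge a_d(A)\ge0$. Put $s_i(A)=\log\max\{a_i(A),1\}$ and $s_{d+1}(A)=0$. For $0\le k\le d$ put
\[
\Phi_k(A)=\sum_{i=1}^k s_i(A)=\max_{0\le i\le k}\log\|\wedge^iA\|,
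\qquad G(A)=\sum_{k=1}^d\Phi_k(A).
\]
These functions are continuous and non-negative, and $\Phi_k(BA)\le\Phi_k(A)+\Phi_k(B)$.

\begin{definition}
For $\mu\in\M_f(M)$ and $N\ge1$ let
\[
\chi_N(f,\mu)=\frac1N\int G(D_xf^N)\,d\mu(x),\qquad
\chi(f,\mu)=\lim_{N\to\infty}\chi_N(f,\mu)=\inf_N\chi_N(f,\mu).
\]
\end{definition}

The function $\chi(f,\cdot)$ is affine and upper semi-continuous. If $\lambda_1(x)\ge\dots\ge\lambda_d(x)\ge-\infty$ are the Lyapunov exponents, the subadditive ergodic theorem gives
\begin{equation}\label{e:chi}
\chi(f,\mu)=\int\sum_{i=1}^d(d+1-i)\lambda_i^+\,d\mu\le\frac{d(d+1)}2R(f),
\end{equation}
where $R(f)=\lim_n\frac1n\log^+\sup_x\|D_xf^n\|$.

Let $M_f=\bigcap_{n\ge0}f^n(M)$. This set carries all invariant measures, and it equals $M$ when $f$ is onto.

\begin{definition}
A \emph{symbolic extension} of $f$ is a two-sided subshift $(Y,\tau)$ over a finite alphabet, together with a continuous surjection $\pi:Y\to M_f$ such that $\pi\circ\tau=f\circ\pi$. Its \emph{extension entropy function} is
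\[
h^\pi_{\rm ext}(\mu)=\sup\{h_\nu(\tau):\nu\in\M_\tau(Y),\ \pi_*\nu=\mu\}.
\]
\end{definition}

\begin{TheoremA}
Every $C^{1+\a}$ map $f:M\to M$ has a symbolic extension with
\[
h^\pi_{\rm ext}(\mu)=h_\mu(f)+C\chi(f,\mu)\qquad\text{for all }\mu\in\M_f(M).
\]
\end{TheoremA}

\begin{CorollaryA1}
Every $C^r$ map $f:M\to M$ with $r>1$ has a symbolic extension $(Y,\tau)$ with
\[
h_{\rm top}(\tau)\le h_{\rm top}(f)+\frac{25\,d^3(d+1)}{\min\{r-1,1\}}\,R(f).
\]
\end{CorollaryA1}

For unstable entropy, a partition of small diameter misses nothing \cite{HHW}. For the full entropy, the next theorem bounds what it can miss, at a scale that does not depend on the measure.

\begin{TheoremB}
For every $N\ge1$ there is $\delta_N>0$ such that, for every $\mu\in\M_f(M)$ and every finite Borel partition $\P$ with $\diam\P\le\delta_N$,
\[
h_\mu(f)-h_\mu(f,\P)\le C\Big(\chi_N(f,\mu)-\chi(f,\mu)+\frac2N\Big).
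\]
The number $\delta_N$ depends only on $M$, $\a$, $N$ and an upper bound for the $C^{1+\a}$ norm of $f$.
\end{TheoremB}

\begin{CorollaryB1}
Let $f_i\to f$ in the $C^1$ topology, with bounded $C^{1+\a}$ norms, and let $\mu_i\in\M_{f_i}(M)$ converge to $\mu$. Then
\[
\limsup_{i\to\infty}\big(h_{\mu_i}(f_i)+C\chi(f_i,\mu_i)\big)\le h_\mu(f)+C\chi(f,\mu).
\]
\end{CorollaryB1}

Compared with the entropy estimates of \cite{LTTY}, this needs neither a spectral gap nor invertibility. On the other hand it involves all partial sums of the positive exponents, whereas \cite{LTTY} uses only one sum and also treats partial entropies.

The existence and duality statements of \cite[Theorems B and D]{HWZ} have the following counterpart.

\begin{CorollaryB2}
Let $s\ge C$. For $\varphi\in C(M,\mathbb R)$ put
\[
P_s(\varphi)=\sup\Big\{h_\mu(f)+s\chi(f,\mu)+\int\varphi\,d\mu:\ \mu\in\M_f(M)\Big\}.
\]
\begin{enumerate}
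\item The supremum is attained at an ergodic measure.
\item For every $\nu\in\M_f(M)$ one has $h_\nu(f)+s\chi(f,\nu)=\inf_\varphi\big(P_s(\varphi)-\int\varphi\,d\nu\big)$.
\end{enumerate}
\end{CorollaryB2}

All of these results come from one weighted count. We state it for a $C^{1+\a}$ map $T:M\to M$, which will later be an iterate of $f$. Let $d_n(z,z')=\max_{0\le j<n}d(T^jz,T^jz')$.

\begin{definition}
The \emph{defect} of $z\in M$ at time $n$ is
\[
\Delta_n(z)=\sum_{j=0}^{n-1}G(D_{T^jz}T)-G(D_zT^n)\ge0 .
\]
For $Z\subset M$ and $\e>0$ put
\[
P(T,Z,n,\e)=\inf_{\mathcal V}\sum_{B\in\mathcal V}\sup_{z\in B}e^{-C\Delta_n(z)},
\]
where $\mathcal V$ runs over the finite covers of $Z$ by non-empty sets of $d_n$-diameter at most $\e$. The \emph{local pressure of $T$ at scale $\delta$} is
\[
\lim_{\e\to0}\limsup_{n\to\infty}\frac1n\log\sup\{P(T,Z,n,\e):\ Z\text{ has $d_n$-diameter at most }\delta\}.
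\]
\end{definition}

\begin{TheoremC}
There is $\delta>0$, depending only on $M$, $\a$ and an upper bound for the $C^{1+\a}$ norm of $T$, such that
\[
P(T,Z,n,\delta e^{-t})\le e^{2C(n+t)}
\]
for all $n\ge1$, all $t\ge0$ and all $Z\subset M$ of $d_n$-diameter at most $\delta$. In particular the local pressure of $T$ at scale $\delta$ is at most $2C$.
\end{TheoremC}

The bound $2C$ does not depend on $T$. For $T=f^N$ it contributes only $2C/N$ per iterate of $f$.

\section{The local pressure}\label{pressure}

This section is devoted to Theorem C.

\subsection{Planes with almost maximal expansion}

The following lemma replaces domination. It makes no assumption on the gap between singular values.

\begin{lemma}\label{linear}
Let $A:V\to V'$ be a linear map between $d$-dimensional Euclidean spaces. Let $F\subset V$ be a subspace of dimension $k\ge1$ on which $A$ is injective, let $J$ be the Jacobian of $A|_F$, and put $\beta=\Phi_k(A)-\log J$. Then $\beta\ge0$, and for every $v\in V$
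\begin{align}
\dist(Av,AF)&\le e^{s_{k+1}(A)+\beta}\dist(v,F),\label{e:lin1}\\
|Av|&\ge e^{s_k(A)-\beta}\big(|v|-2e^{\beta}\dist(v,F)\big).\label{e:lin2}
\end{align}
\end{lemma}

\begin{proof}
We have $J\le\|\wedge^kA\|\le e^{\Phi_k(A)}$, so $\beta\ge0$. Inequality \eqref{e:lin1} is trivial if $k=d$. If $k<d$ and $e_1,\dots,e_k$ is an orthonormal basis of $F$, then
\[
J\dist(Av,AF)=|Ae_1\wedge\dots\wedge Ae_k\wedge Av|\le e^{\Phi_{k+1}(A)}\dist(v,F),
\]
which is \eqref{e:lin1}.

The product of the $k-1$ largest singular values of $A|_F$ is at most $e^{\Phi_{k-1}(A)}$. Hence the smallest one is at least $Je^{-\Phi_{k-1}(A)}=e^{s_k(A)-\beta}$.

Write $v=v_1+v_2$ with $v_1\in F$ and $v_2\perp F$. Let $\Pi$ be the orthogonal projection onto $AF$, and let $w\in F$ satisfy $Aw=\Pi Av_2$. If $w\ne0$, choose the basis above with $e_1=w/|w|$. Since $\Pi$ fixes each $Ae_i$ and does not increase volumes,
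\[
|w|J=|Aw\wedge Ae_2\wedge\dots\wedge Ae_k|\le|Av_2\wedge Ae_2\wedge\dots\wedge Ae_k|\le e^{\Phi_k(A)}|v_2|.
\]
So $|w|\le e^\beta|v_2|$, also when $w=0$. Therefore
\[
|Av|\ge|\Pi Av|=|A(v_1+w)|\ge e^{s_k(A)-\beta}\big(|v|-|v_2|-e^\beta|v_2|\big),
\]
and \eqref{e:lin2} follows.
\end{proof}

\subsection{The scale and the type of an orbit}

We choose $H\ge1$ and then $\delta>0$ with $H\delta^\a\le1$, so that the following three properties hold.

\begin{itemize}
\item[(P1)] If $d(z,z')\le\delta$, then $v=\exp_z^{-1}z'$ and $v'=\exp_{Tz}^{-1}Tz'$ are defined, and
\[
|v'-D_zT\,v|\le H|v|^{1+\a}.
\]
\item[(P2)] If $d(z,z')\le\delta$, then $|s_i(D_zT)-s_i(D_{z'}T)|\le1$ for all $i$.
\item[(P3)] If $0<\rho\le r\le\delta$, every subset of $M$ of diameter at most $r$ can be partitioned into at most $e^{3d}(r/\rho)^d$ sets of diameter at most $\rho$.
\end{itemize}

Property (P1) is Taylor's formula for the maps $\exp_{Tz}^{-1}\circ T\circ\exp_z$. Property (P2) holds because $s_i$ is $1$-Lipschitz in the operator norm. For (P3), take $\delta$ so small that each $\exp_z$ is $2$-Lipschitz on the ball of radius $\delta$, and cover a Euclidean ball of radius $r$ by $(1+8r/\rho)^d$ balls of radius $\rho/4$. The constants $H$ and $\delta$ depend only on the data listed in Theorem C.

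Fix $n\ge1$ and a non-empty set $Z$ of $d_n$-diameter at most $\delta$. Choose $x\in Z$ and put
\[
\sigma_i(j)=s_i(D_{T^jx}T),\qquad 1\le i\le d+1,\quad 0\le j<n .
\]
Thus $\sigma_1(j)\ge\dots\ge\sigma_{d+1}(j)=0$.

For $z\in Z$ write $z_j=T^jz$ and $A_j(z)=D_{z_j}T$. Let $u(z)$ be the number of singular values of $D_zT^n$ that exceed $1$. For $1\le k\le u(z)$ choose a $k$-plane $F^k_0(z)\subset T_zM$ on which the Jacobian of $D_zT^n$ is maximal. This Jacobian equals $e^{\Phi_k(D_zT^n)}$. Put $F^k_j(z)=D_zT^jF^k_0(z)$. Each $A_j(z)$, $0\le j<n$, is injective on $F^k_j(z)$. Let $\beta^k_j(z)\ge0$ be the number that Lemma \ref{linear} attaches to this map and this plane, and define the positive integers
\[
\ell_j(z)=1+\Big\lceil\sum_{k=1}^{u(z)}\beta^k_j(z)\Big\rceil,\qquad 0\le j<n .
\]
We call $(u(z),\ell_0(z),\dots,\ell_{n-1}(z))$ the \emph{type} of $z$. The planes for different $k$ need not be nested, and no measurability in $z$ is required.

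\begin{lemma}\label{budget}
If $z\in Z$ has type $(u,\ell_0,\dots,\ell_{n-1})$, then
\[
\sum_{j=0}^{n-1}\ell_j\le\Delta_n(z)+2n,\qquad \sum_{j=0}^{n-1}\sigma_{u+1}(j)\le\Delta_n(z)+n .
\]
\end{lemma}

\begin{proof}
Write $\Delta_n(z)=\sum_{k=1}^d\Delta^k$, where $\Delta^k=\sum_j\Phi_k(A_j(z))-\Phi_k(D_zT^n)\ge0$. Jacobians multiply along the orbit, so $\sum_j\beta^k_j(z)=\Delta^k$ for $k\le u$. This gives the first inequality.

The second one is trivial if $u=d$. If $u<d$, then
\[
\Phi_{u+1}(D_zT^n)=\Phi_u(D_zT^n)\le\sum_j\Phi_u(A_j(z)).
\]
Hence $\Delta^{u+1}\ge\sum_js_{u+1}(A_j(z))$, and (P2) finishes the proof.
\end{proof}

Since $\Delta_n$ is bounded on $M$, only finitely many types occur.

\subsection{Counting the orbits of one type}

Fix a type $(u,\ell_0,\dots,\ell_{n-1})$ that occurs, and let $Z'\subset Z$ be the set of points of this type. For $z,z'\in Z'$, $1\le k\le u$ and $0\le j<n$ put
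\[
v_j=\exp_{z_j}^{-1}z'_j,\qquad r_j=|v_j|=d(z_j,z_j'),\qquad p_j=\dist\big(v_j,F^k_j(z)\big).
\]
Note that $\beta^k_j(z)+1\le\ell_j$. So (P1), (P2) and Lemma \ref{linear} give, for $0\le j\le n-2$,
\begin{align}
r_{j+1}&\le e^{\sigma_1(j)+2}\,r_j,\label{e:up}\\
p_{j+1}&\le e^{\sigma_{k+1}(j)+\ell_j}p_j+Hr_j^{1+\a},\label{e:normal}\\
r_{j+1}&\ge e^{\sigma_k(j)-\ell_j}\big(r_j-2e^{\ell_j}p_j\big)-Hr_j^{1+\a}.\label{e:low}
\end{align}
Inequality \eqref{e:up} involves no plane and also holds when $u=0$. Inequality \eqref{e:low} is trivial when the bracket is negative.

For an interval of integers $I=[a,b]\subset[0,n-1]$, with $a\le b$, put
\[
\ell(I)=\sum_{j=a}^{b}\ell_j,\qquad \sigma_i(I)=\sum_{j=a}^{b-1}\sigma_i(j).
\]
The index $b$ is deliberately omitted from the second sum. For $t\ge0$, let $\mathcal N(I,t)$ be the least cardinality of a partition of $Z'$ such that any two points of one element satisfy $r_j\le\delta e^{-t}$ for all $j\in I$.

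\begin{proposition}\label{count}
For every $0\le k\le u$, every interval $I\subset[0,n-1]$ and every $t\ge0$,
\begin{equation}\label{e:count}
\log\mathcal N(I,t)\le(5+42k)\frac d\a\,\ell(I)+2d\big(\sigma_{k+1}(I)+t\big).
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $k$. Write $I=[a,b]$ and $\e=\delta e^{-t}$.

Let $k=0$. By (P3), $Z'$ splits into at most $e^{3d+dt}$ sets whose images under $T^a$ have diameter at most $\e$. Suppose a subset of $Z'$ has diameter at most $\e$ at a time $j<b$. By \eqref{e:up} it has diameter at most $\min\{\delta,e^{\sigma_1(j)+2}\e\}$ at time $j+1$. So it splits into at most $e^{5d+d\sigma_1(j)}$ sets of diameter at most $\e$ at that time. As every $\ell_j\ge1$, we get
\[
\log\mathcal N(I,t)\le5d\,\ell(I)+d(\sigma_1(I)+t).
\]

Now let $1\le k\le u$, and assume \eqref{e:count} for $k-1$, for all intervals and all $t$.

\smallskip
\emph{Step 1: cutting $I$ into blocks.} Define
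\[
w_a=0,\qquad w_{j+1}=\max\{0,\ w_j+6\ell_j-\a\sigma_k(j)\}\quad(a\le j<b).
\]
Partition $I$ into intervals, called blocks, each of which starts at a zero of $w$ and contains no other zero. If $J=[a',b']$ is a block and $j\in J$, then
\[
0\le w_j=\sum_{i=a'}^{j-1}\big(6\ell_i-\a\sigma_k(i)\big).
\]
Taking $j=b'$ gives the first of the following inequalities, and dropping the negative terms gives the second:
\begin{equation}\label{e:block}
\sigma_k(J)\le\frac6\a\,\ell(J),\qquad w_j+6\ell_j\le6\ell(J)\quad(j\in J).
\end{equation}

\smallskip
\emph{Step 2: the partition.} For each block $J$ take a partition of $Z'$ that realizes $\mathcal N(J,6\ell(J)/\a)$. By the induction hypothesis and \eqref{e:block}, the logarithm of its cardinality is at most
\[
\big(5+42(k-1)\big)\frac d\a\,\ell(J)+\frac{24d}\a\,\ell(J).
\]
Next put
\[
\eta=\delta\exp\big(-t-\sigma_{k+1}(I)-6\ell(I)\big).
\]
By (P3), take one partition of $Z'$ whose elements have diameter at most $\eta$ at time $a$, and one whose elements have diameter at most $\eta$ at time $b$. The logarithms of their cardinalities add up to at most
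\[
2\big(3d+d\log(\delta/\eta)\big)\le18d\,\ell(I)+2d\big(\sigma_{k+1}(I)+t\big).
\]
The blocks partition $I$. So the logarithm of the cardinality of the common refinement of all these partitions is at most the right side of \eqref{e:count}.

Let $z,z'$ lie in one element of this refinement. It remains to show that $r_j\le\e$ on $I$. We know that $r_a\le\eta$ and $r_b\le\eta$. If $j$ lies in the block $J$, then $r_j^\a\le\delta^\a e^{-6\ell(J)}$. Together with \eqref{e:block} and $H\delta^\a\le1$, this gives
\begin{equation}\label{e:small}
Hr_j^\a\le He^{w_j}r_j^\a\le e^{-6\ell_j}\le\tfrac18e^{-\ell_j}\qquad(j\in I).
\end{equation}

\smallskip
\emph{Step 3: the two orbits stay on an approximate leaf.} Put $\eta_a=\eta$ and $\eta_{j+1}=\eta_je^{\sigma_{k+1}(j)+2\ell_j}$. We claim that
\begin{equation}\label{e:leaf}
p_j\le m_j:=\max\big\{He^{w_j}r_j^{1+\a},\ \eta_j\big\}\qquad(j\in I).
\end{equation}
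This holds for $j=a$, because $p_a\le r_a\le\eta$. Assume it for some $j<b$. There are two cases.

\emph{Case 1: $p_j>\frac18e^{-\ell_j}r_j$.} By \eqref{e:small} we have $p_j>He^{w_j}r_j^{1+\a}$. So \eqref{e:leaf} forces $p_j\le\eta_j$, and therefore
\begin{equation}\label{e:case1}
r_j\le8e^{\ell_j}\eta_j .
\end{equation}
Moreover $Hr_j^{1+\a}<p_j\le\eta_j$. Now \eqref{e:normal} gives $p_{j+1}\le2e^{\sigma_{k+1}(j)+\ell_j}\eta_j\le\eta_{j+1}$.

\emph{Case 2: $p_j\le\frac18e^{-\ell_j}r_j$.} By \eqref{e:low}, \eqref{e:small} and $\sigma_k(j)\ge0$,
\begin{equation}\label{e:case2}
r_{j+1}\ge\tfrac34e^{\sigma_k(j)-\ell_j}r_j-\tfrac18e^{-\ell_j}r_j\ge\tfrac12e^{\sigma_k(j)-\ell_j}r_j .
\end{equation}
Since $Hr_j^{1+\a}\le m_j$, inequality \eqref{e:normal} gives $p_{j+1}\le2e^{\sigma_{k+1}(j)+\ell_j}m_j$. If $m_j=\eta_j$, this is at most $\eta_{j+1}$. Otherwise we use \eqref{e:case2}, together with $\sigma_{k+1}(j)\le\sigma_k(j)$, $\a\le1$ and $8\le e^{3\ell_j}$:
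\begin{align*}
p_{j+1}&\le2e^{\sigma_{k+1}(j)+\ell_j}\,He^{w_j}\big(2e^{\ell_j-\sigma_k(j)}\big)^{1+\a}r_{j+1}^{1+\a}\\
&\le8He^{w_j+3\ell_j-\a\sigma_k(j)}r_{j+1}^{1+\a}\le He^{w_{j+1}}r_{j+1}^{1+\a}.
\end{align*}

In both cases $p_{j+1}\le m_{j+1}$, so \eqref{e:leaf} holds on $I$.

\smallskip
\emph{Step 4: going backwards from time $b$.} By Step 3, each $j\in[a,b-1]$ satisfies \eqref{e:case1} or \eqref{e:case2}. The sequence $\eta_j$ increases, so in either case
\[
r_j\le e^{4\ell_j}\max\{\eta_b,\ r_{j+1}\}.
\]
Starting from $r_b\le\eta\le\eta_b$, we obtain for every $j\in I$
\[
r_j\le e^{4\ell(I)}\eta_b\le\eta\,e^{\sigma_{k+1}(I)+6\ell(I)}=\e .\qedhere
\]
\end{proof}

\subsection{Summing over the types}

\begin{proof}[Proof of Theorem C]
Put $K=47d^2/\a$ and $I=[0,n-1]$. Consider the set $Z'$ of points of type $(u,\ell_0,\dots,\ell_{n-1})$. By Proposition \ref{count} with $k=u$, it has a partition into at most
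\[
\exp\big(K\ell(I)+2d\,\sigma_{u+1}(I)+2dt\big)
\]
sets of $d_n$-diameter at most $\delta e^{-t}$. Since $C\ge K+1+2d$ and $\Delta_n\ge0$, Lemma \ref{budget} gives for $z\in Z'$
\[
C\Delta_n(z)\ge(K+1)\big(\ell(I)-2n\big)+2d\big(\sigma_{u+1}(I)-n\big).
\]
So the total weight of these sets is at most
\[
\exp\big(-\ell(I)+(2K+2+2d)n+2dt\big).
\]
The sum of $e^{-\ell(I)}$ over all sequences of $n$ positive integers equals $(e-1)^{-n}\le1$. The index $u$ takes at most $d+1\le e^{dn}$ values. Hence
\[
P(T,Z,n,\delta e^{-t})\le\exp\big((2K+2+3d)n+2dt\big)\le e^{2C(n+t)}.\qedhere
\]
\end{proof}

\section{Metric entropy at small scales}\label{entropy}

\subsection{From local pressure to entropy}

Let $\delta_N$ be the constant given by Theorem C for $T=f^N$. For use in Section \ref{extensions}, we prove Theorem B for partitions of an arbitrary extension of $f$.

\begin{proposition}\label{factor}
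Let $S$ be a measure preserving map of a probability space $(\Omega,m)$. Let $p:\Omega\to M$ be measurable with $p\circ S=f\circ p$, and put $\mu=p_*m$. If $\P$ is a finite measurable partition of $\Omega$ with $\diam p(P)\le\delta_N$ for all $P\in\P$, then
\[
h_\mu(f)\le h_m(S,\P)+C\Big(\chi_N(f,\mu)-\chi(f,\mu)+\frac2N\Big).
\]
\end{proposition}

\begin{proof}
Let $T=f^N$; the metric $d_n$ and the defect $\Delta_n$ refer to $T$. Fix $t\ge0$, and put $\e=\delta_Ne^{-t}$ and $\P_n=\bigvee_{i=0}^{nN-1}S^{-i}\P$.

For $A\in\P_n$ the set $p(A)$ has $d_n$-diameter at most $\delta_N$. By Theorem C it has a finite cover $\{B_i\}$ by sets of $d_n$-diameter at most $\e$ such that
\[
\log\sum_ie^{c_i}\le2C(n+t)+1,\qquad\text{where }c_i=\sup_{B_i}(-C\Delta_n).
\]
As $\Delta_n$ is continuous, we may take the $B_i$ closed. Partition $A$ into measurable sets $A_i\subset p^{-1}B_i$. If $m(A)>0$, put $q_i=m(A_i)/m(A)$. Jensen's inequality gives $\sum_iq_i(c_i-\log q_i)\le\log\sum_ie^{c_i}$, and therefore
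\[
-\sum_iq_i\log q_i\le2C(n+t)+1+\frac C{m(A)}\int_A\Delta_n\circ p\,dm .
\]
Let $\mathcal C_n$ be the partition of $\Omega$ formed by all the sets $A_i$, as $A$ ranges over $\P_n$. Since $\int\Delta_n\,d\mu=nN(\chi_N(f,\mu)-\chi_{nN}(f,\mu))$, averaging over $A$ gives
\begin{equation}\label{e:Cn}
H_m(\mathcal C_n)\le H_m(\P_n)+CnN\big(\chi_N(f,\mu)-\chi_{nN}(f,\mu)\big)+2C(n+t)+1 .
\end{equation}

Let $\Q$ be a finite Borel partition of $M$ with $\mu(\partial\Q)=0$. Let $U_\e$ be the closed set of points within distance $\e$ of two different elements of $\Q$. Then $\mu(U_\e)\to0$ as $\e\to0$. If $E\in\mathcal C_n$, $0\le j<n$, and $T^jp(E)$ meets two elements of $\Q$, then $T^jp(E)\subset U_\e$. The union of these sets $E$ has measure at most $\mu(U_\e)$. Hence
\[
H_m(p^{-1}T^{-j}\Q\,|\,\mathcal C_n)\le\mu(U_\e)\log\#\Q,
\]
and so
\[
H_\mu\Big(\bigvee_{j=0}^{n-1}T^{-j}\Q\Big)\le H_m(\mathcal C_n)+n\mu(U_\e)\log\#\Q .
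\]
Insert \eqref{e:Cn}, divide by $nN$, let $n\to\infty$, and then let $t\to\infty$. We get
\[
\frac1Nh_\mu(T,\Q)\le h_m(S,\P)+C\Big(\chi_N(f,\mu)-\chi(f,\mu)+\frac2N\Big).
\]
As $\diam\Q\to0$, the left side tends to $h_\mu(T)/N=h_\mu(f)$; see \cite[Theorem 8.3]{W}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Proposition \ref{factor} with $\Omega=M$ and $p$ the identity. The $C^{1+\a}$ norm of $f^N$ is bounded in terms of $N$ and the norm of $f$, which gives the assertion on $\delta_N$.
\end{proof}

\subsection{Upper semi-continuity and equilibrium states}

\begin{proof}[Proof of Corollary B.1]
The measure $\mu$ is $f$-invariant. Fix $N$. One number $\delta_N$ serves for all the maps $f_i$. Choose a finite partition $\P$ with $\diam\P\le\delta_N$ and $\mu(\partial\P)=0$. By Theorem B, for every $n$,
\[
h_{\mu_i}(f_i)+C\chi(f_i,\mu_i)\le\frac1nH_{\mu_i}\Big(\bigvee_{j=0}^{n-1}f_i^{-j}\P\Big)+C\chi_N(f_i,\mu_i)+\frac{2C}N .
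\]
The image of $\mu_i$ under $x\mapsto(x,f_ix,\dots,f_i^{n-1}x)$ converges to the corresponding image of $\mu$. For the latter measure, products of elements of $\P$ have null boundary. Also $\chi_N(f_i,\mu_i)\to\chi_N(f,\mu)$. So the right side converges to the same expression for $(f,\mu)$. Let $n\to\infty$, use $h_\mu(f,\P)\le h_\mu(f)$, and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary B.2]
The function $\Psi(\mu)=h_\mu(f)+s\chi(f,\mu)$ is bounded and affine. It is upper semi-continuous, by Corollary B.1 and the upper semi-continuity of $(s-C)\chi(f,\cdot)$. So the maximizers of $\Psi(\mu)+\int\varphi\,d\mu$ form a non-empty compact face of $\M_f(M)$. An extreme point of this face is ergodic, which proves (1).

In (2), the inequality $\le$ follows from the definition of $P_s$. By the Hahn--Banach theorem, $\Psi$ is the infimum of its majorants of the form $\mu\mapsto c-\int\varphi\,d\mu$. Each such majorant satisfies $P_s(\varphi)\le c$, which gives the opposite inequality.
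\end{proof}

\section{Symbolic extensions}\label{extensions}

\subsection{The entropy theory of symbolic extensions}

We use two published results. A topological extension $p:(X,S)\to(X',S')$ is called \emph{principal} if $h_m(S)=h_{p_*m}(S')$ for every $m\in\M_S(X)$.

\begin{theorem}[\cite{BD}; see also \cite{DH}]\label{principal}
Every homeomorphism of a compact metric space with finite topological entropy has a principal extension which is a homeomorphism of a zero-dimensional compact metric space.
\end{theorem}

\begin{theorem}[{\cite[Theorem 5.5]{BD}}]\label{sex}
Let $S$ be a homeomorphism of a zero-dimensional compact metric space $X$, with finite topological entropy. Let $\P_1\le\P_2\le\cdots$ be finite clopen partitions with diameters tending to $0$, and put $h_k(m)=h_m(S,\P_k)$. Let $E:\M_S(X)\to\mathbb R$ be bounded and affine. Suppose that $E-h_k$ is non-negative and upper semi-continuous for every $k$. Then $(X,S)$ has a symbolic extension whose extension entropy function is $E$.
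\end{theorem}

\subsection{Construction of the extension}

\begin{proof}[Proof of Theorem A]
The map $f$ is Lipschitz, so it has finite entropy. Its natural extension is a homeomorphism and a principal extension of $(M_f,f)$. By Theorem \ref{principal} there is therefore a principal extension $p:(X,S)\to(M_f,f)$ in which $X$ is zero-dimensional and $S$ is a homeomorphism. Choose $\P_k$ and $h_k$ as in Theorem \ref{sex}, and put
\[
E(m)=h_m(S)+C\chi(f,p_*m)=h_{p_*m}(f)+C\chi(f,p_*m).
\]
This function is bounded and affine, and $E\ge h_k$ for every $k$.

Fix $k$. For each $N$, the uniform continuity of $p$ gives $k_N\ge\max\{k,N\}$ such that $\diam p(P)\le\delta_N$ for all $P\in\P_{k_N}$. Define
\[
V_N(m)=h_{k_N}(m)-h_k(m)+C\chi_N(f,p_*m)+\frac{2C}N .
\]
The term $\chi_N(f,p_*m)$ is continuous in $m$. By subadditivity,
\[
h_{k_N}(m)-h_k(m)=\inf_n\frac1nH_m\Big(\bigvee_{j=0}^{n-1}S^{-j}\P_{k_N}\,\Big|\,\bigvee_{j=0}^{n-1}S^{-j}\P_k\Big).
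\]
The partitions are clopen, so this is an infimum of continuous functions of $m$. Thus $V_N$ is upper semi-continuous.

Proposition \ref{factor}, applied to $\P_{k_N}$, says that $E-h_k\le V_N$. On the other hand, $h_{k_N}(m)\to h_m(S)$ and $\chi_N(f,p_*m)\to\chi(f,p_*m)$ for every $m$. So $V_N\to E-h_k$ pointwise, and hence
\[
E-h_k=\inf_NV_N
\]
is upper semi-continuous.

Theorem \ref{sex} now gives a symbolic extension $\pi':(Y,\tau)\to(X,S)$ with extension entropy function $E$. Put $\pi=p\circ\pi'$. Every $\mu\in\M_f(M)$ has an invariant lift to $X$, and $E$ takes the same value on all its lifts. Therefore
\[
h^\pi_{\rm ext}(\mu)=\sup\{E(m):p_*m=\mu\}=h_\mu(f)+C\chi(f,\mu).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary A.1]
A $C^r$ map is $C^{1+\a}$ with $\a=\min\{r-1,1\}$. For the extension of Theorem A, the variational principle and \eqref{e:chi} give
\[
h_{\rm top}(\tau)=\sup_\mu h^\pi_{\rm ext}(\mu)\le h_{\rm top}(f)+\frac{50d^2}\a\cdot\frac{d(d+1)}2R(f).\qedhere
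\]
\end{proof}

\end{document}
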